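\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cM}{{\mathcal M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\large Cubic Schr\"odinger equation: well-posedness in the energy space\\ for three-dimensional Lipschitz domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf Abstract.} We study the equation $iu_t+\Delta u=\pm|u|^2u$ in a three-dimensional Lipschitz domain with the Dirichlet condition. We prove that weak solutions in $L_\infty(0,T;H^1_0)$ are unique. Hence the defocusing problem is globally well posed in the energy space. The metric may be any Lipschitz one, so the result covers all compact Riemannian three-manifolds with smooth boundary, with the Dirichlet or the Neumann condition.

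\section{Introduction}

This note settles the uniqueness question for finite energy solutions of the cubic Schr\"odinger equation in three-dimensional domains. The problem reads
\begin{equation}\label{nls}
\begin{array}{lcl}
iu_t+\Delta u=\sigma|u|^2u & {\rm in} & \Omega\times(0,T),\\
u=0 & {\rm on} & \partial\Omega\times(0,T),\\
u|_{t=0}=u_0 & {\rm in} & \Omega,
\end{array}
\end{equation}
where $u$ is complex valued, and $\sigma=1$ (defocusing case) or $\sigma=-1$ (focusing case).

System \eqref{nls} is the basic model of a Bose--Einstein condensate in a container. It formally conserves the mass $\int_\Omega|u|^2dx$ and the energy
$$
E(u)=\frac12\int_\Omega|\nabla u|^2dx+\frac\sigma4\int_\Omega|u|^4dx .
$$
A compactness argument gives a weak solution for each $u_0\in H^1_0(\Omega)$, which is global if $\sigma=1$, see \cite[Chapter 3]{Ca}. The Gronwall inequality would give uniqueness under the condition
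\begin{equation}\label{classical}
|u|^2\in L_1(0,T;L_\infty(\Omega)),
\end{equation}
but the energy provides only $|u|^2\in L_\infty(0,T;L_3(\Omega))$. In the whole space the gap is closed by the Strichartz estimates. In a bounded domain these estimates lose derivatives, and those known for general domains are too weak for the cubic power.

In two dimensions the problem was solved by Brezis and Gallouet \cite{BG} for $H^2$ data, and by Vladimirov \cite{Vl} and Ogawa \cite{Og} in the energy space. In three dimensions Burq, G\'erard and Tzvetkov \cite{BGT} proved global well-posedness in $H^1$ on smooth compact manifolds without boundary. The uniqueness proofs in \cite{Vl}, \cite{Og}, \cite{BGT} descend from the argument of Yudovich \cite{Yu}. In the presence of a boundary, the energy space has been reached in special geometries. These include non-trapping exterior domains \cite{An2}, \cite{PV}, radial data in a ball \cite{An3}, strictly concave boundaries \cite{Iv1} and a model convex domain \cite{Iv2}. On general compact manifolds with boundary, the Strichartz estimates of Anton \cite{An1} and of Blair, Smith and Sogge \cite{BSS} handle only powers below the cubic one. The result closest to ours is due to Planchon \cite{Pl}: in any smooth bounded $\Omega\subset\R^3$ the defocusing problem \eqref{nls} is globally well posed in $H^s_0$ for $1<s\le3$. To our knowledge the case $s=1$ has remained open for general bounded domains, even smooth ones. We solve it, and we need only Lipschitz regularity of the boundary and of the metric.

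Our standing assumption is the following.

\smallskip

{\bf (G)} {\it $M$ is either $\R^3$ or a smooth compact three-manifold without boundary, and $g$ is a Lipschitz Riemannian metric on $M$. If $M=\R^3$, then $g$ is globally Lipschitz and uniformly comparable with the Euclidean metric. The set $\Omega\subset M$ is open and its boundary is compact, possibly empty. Near each boundary point, in some smooth chart, $\Omega$ is the region above a Lipschitz graph.}

\smallskip

The main example is a bounded Lipschitz domain in Euclidean space. The exterior of any bounded Lipschitz obstacle, trapping or not, is allowed as well. We write $A=-\Delta$ for the self-adjoint operator in $L_2(\Omega)$ given by the form $\int_\Omega|\nabla f|^2dx$ on $H^1_0(\Omega)$, where the gradient and the volume are those of $g$. We put
$$
\cL=i\partial_t-A .
$$

By a weak solution to \eqref{nls} on a bounded interval $I\ni0$ we mean a function $u\in L_\infty(I;H^1_0(\Omega))$ such that $\cL u=\sigma|u|^2u$ in the sense of distributions and $u(0)=u_0$. Such a function is Lipschitz in time with values in $H^{-1}$. Hence it is continuous in $L_2$ and weakly continuous in $H^1_0$, and the initial condition is meaningful. No energy inequality is assumed.

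We begin with the principal result.

\smallskip

{\it {\bf Theorem A.} Assume {\rm (G)}. For each $R>0$ there is $T>0$ such that \eqref{nls} has a weak solution on $[-T,T]$ whenever $\|u_0\|_{H^1}\le R$. If $\sigma=1$, the solution exists for all $t\in\R$. On any interval $I\ni 0$ there is at most one weak solution with a given initial datum. It belongs to $C(I;H^1_0(\Omega))$ and conserves the mass and the energy.}

\smallskip

Dependence on the data is H\"older continuous in $L_2$ and continuous in the energy space.

\smallskip

{\it {\bf Theorem B.} Assume {\rm (G)}. Let $u,\tilde u$ be weak solutions on $[0,T]$ whose $H^1$ norms are bounded by $R$. Then, with $C=C(\Omega,g,R)$,
\begin{equation}\label{holder}
\|u(t)-\tilde u(t)\|_{L_2}\le C\|u(0)-\tilde u(0)\|_{L_2}^{\exp(-Ct)}\qquad\mbox{for }t\in[0,T].
\end{equation}
If weak solutions $u^k$ are bounded in $L_\infty(0,T;H^1_0)$ and $u^k(0)\to u(0)$ in $H^1_0$, then $u^k\to u$ in $C([0,T];H^1_0)$.}

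\smallskip

The third result is the three-dimensional counterpart of the Brezis--Gallouet theorem. For smooth Euclidean domains, persistence of this regularity is contained in \cite{Pl}.

\smallskip

{\it {\bf Theorem C.} Assume {\rm (G)}, $\sigma=1$ and $u_0\in\Dom(A)$. Then $u\in C(\R;\Dom(A))$ and, with $C=C(\Omega,g,\|u_0\|_{H^1})$,
\begin{equation}\label{growth}
\ln\big(e+\|Au(t)\|_{L_2}\big)\le Ce^{C|t|}\ln\big(e+\|Au_0\|_{L_2}\big).
\end{equation}}

The plan of the proofs is taken from Mucha's work \cite{M} on the transport equation, which builds on \cite{MR}. There a coefficient $f$ fails the analogue of \eqref{classical}, but it lies in $BMO$. Its integral against a density $h$ is then bounded by $\|h\|_{L_1}$ times a single logarithm, which involves a stronger norm of $h$. This turns the energy estimate for a difference of solutions into
\begin{equation}\label{ode}
\dot X\le CX\ln(e+1/X),\qquad X(0)=0,
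\end{equation}
and the Osgood lemma gives $X\equiv0$. Freezing the logarithm gives H\"older stability.

In our problem $f=|u|^2$, and at a fixed time this function need not be anywhere near $BMO$. We show that the logarithmic inequality nevertheless holds after integration in time, provided that $h=|w|^2$ is the density of another Schr\"odinger wave. For $\mu\in\{1,2,4,\dots\}$ let $\Pi_\mu={\bf 1}_{[\mu,2\mu)}(\sqrt{1+A})$. We write $u_\mu=\Pi_\mu u$, $u_{<N}=\Pi_{<N}u=\sum_{\mu<N}u_\mu$ and $u_{\ge N}=u-u_{<N}$.

\smallskip

{\it {\bf Theorem D.} Assume {\rm (G)}. Let $I=[t_0,t_1]$, $u,w\in L_\infty(I;H^1_0)$, $\cL w\in L_\infty(I;H^{-1})$, and let $\|u\|_{H^1}+\|\cL u\|_{L_2}\le R$ a.e. on $I$. Put
$$
J=\int_I\big(\|w\|_{L_2}^2+\|\cL w\|_{H^{-1}}^2\big)dt,\qquad Y=\sup_I\|w\|_{L_2}^2 .
$$
There is $C_0=C_0(\Omega,g)$ such that for all $0<\epsilon\le1$ and all dyadic $N\ge2$
\begin{equation}\label{trunc}
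\int_I\!\int_\Omega|u_{<N}|^2|w|^2dx\,dt\le\epsilon R^2Y+C_0R^2J\Big[\frac1\epsilon+\ln N\Big].
\end{equation}
Moreover, if $J>0$, then
\begin{equation}\label{log}
\int_I\!\int_\Omega|u|^2|w|^2dx\,dt\le\epsilon R^2Y+C_0R^2J\Big[\frac1\epsilon+\ln\Big(e+\frac1J\int_I\|w\|_{H^1}^2dt\Big)\Big].
\end{equation}}

The proof, given in full in the Appendix, uses no Strichartz estimate. It rests on the interaction Morawetz inequality of \cite{CKSTT}, viewed as a virial inequality for a tensor product as in \cite{CGT}. Such inequalities were adapted to variable metrics in \cite{HTW} and to domains by Planchon and Vega \cite{PV}. Planchon \cite{Pl} used a weight smoothed at the scale of the lower frequency to get bilinear bounds in smooth domains, and our estimate \eqref{bil} is a version of his. Interaction identities are also applied directly to nonlinear solutions in \cite{IT}.

Two points are new here. First, \eqref{bil} admits right-hand sides $\cL u\in L_2$ and $\cL w\in H^{-1}$, which is exactly what the energy provides for a solution and for a difference of solutions. It is also square summable in frequency, so only one logarithm is lost. Second, we obtain \eqref{bil} for Lipschitz boundaries and metrics. We freeze the metric in the weight, and we replace boundary integrals by a one-sided variation, in the spirit of Savar\'e's method for elliptic problems \cite{Sa}.

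\smallskip

{\it {\bf Remark.} Theorems A, B and C hold on every compact Riemannian three-manifold with smooth boundary, both for the Dirichlet and for the Neumann condition. In the latter case $H^1_0$ is replaced by $H^1$ and $A$ by the Neumann Laplacian.}

\smallskip

To see this, glue two copies of the manifold along the boundary in geodesic normal coordinates, as in \cite{An1}. The result is a compact manifold $M$ without boundary, with a Lipschitz metric. The Dirichlet problem then falls under (G). Even extension identifies $H^1$ of the original manifold with the even part of $H^1(M)$, and it intertwines the two Laplacians. So weak solutions of the Neumann problem are exactly the even weak solutions on $M$. By Theorem A a solution with an even datum stays even, and the Remark follows. We do not treat the Neumann condition on boundaries which are only Lipschitz, nor powers above the cubic one.

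\smallskip

From now on $\|\cdot\|$ is the $L_2$ norm, $\|f\|_{H^{\pm1}}=\|(1+A)^{\pm1/2}f\|$, and $C,c$ are positive constants. By $d$ we denote the distance of a fixed smooth metric on $M$, the Euclidean one if $M=\R^3$. We use the embedding $H^1_0\subset L_6$, its dual $L_{6/5}\subset H^{-1}$, and the consequence
\begin{equation}\label{tail}
\int_\Omega|f_{\ge N}|^2|h|^2dx\le\|f_{\ge N}\|\,\|f_{\ge N}\|_{L_6}\|h\|_{L_6}^2\le\frac CN\|f\|_{H^1}^2\|h\|_{H^1}^2 .
\end{equation}
We also quote the Gaussian bound for the kernel $p_t$ of $e^{-tA}$:
$$
0\le p_t(x,y)\le Ct^{-3/2}e^{-c\,d(x,y)^2/t},\qquad\int_\Omega p_t(x,y)dy\le1\qquad(0<t\le1).
$$
It holds on $M$ for any measurable metric comparable with the smooth one, and the Dirichlet kernel is dominated by the kernel of $M$, see \cite{Da}, \cite{SC}. If $f=\Pi_\mu f$ and $v=e^{A/\mu^2}f$, then $\|v\|\le e^4\|f\|$, and the Schwarz inequality gives
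\begin{equation}\label{point}
|f(x)|^2\le C\mu^3\int_\Omega\frac{|v(y)|^2\,dy}{(1+\mu d(x,y))^{7}},\qquad\|f\|_{L_\infty}\le C\mu^{3/2}\|f\| .
\end{equation}

\section{Proof of Theorem A}

The construction of solutions is classical \cite{Ca}, and we recall it in our setting. Consider
\begin{equation}\label{gal}
\cL u^N=\sigma\Pi_{<N}(|u^N|^2u^N),\qquad u^N(0)=\Pi_{<N}u_0 .
\end{equation}
This is an ordinary differential equation with a locally Lipschitz right-hand side in the Hilbert space $\Pi_{<N}L_2$. It conserves the mass and the energy, so its solution is global.

Let $\|u_0\|_{H^1}\le R$. As long as $\|u^N\|_{H^1}\le2R$, we have $\|u^N_t\|_{H^{-1}}\le C$. By interpolation $\|u^N(t)-u^N(0)\|\le C|t|^{1/2}$, and so $\int_\Omega|u^N|^4dx$ changes by at most $C|t|^{1/2}$. The conservation laws give $\|u^N(t)\|_{H^1}^2\le R^2+C|t|^{1/2}$. Thus the bound $2R$ persists on an interval $[-T,T]$ with $T=T(R)$.

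By the Arzel\`a--Ascoli theorem, along a subsequence $u^N(t)\rightharpoonup u(t)$ in $H^1_0$ for all $|t|\le T$. The convergence is strong in $L_2$ on bounded sets, hence $|u^N|^2u^N\rightharpoonup|u|^2u$ in $L_2$ for each $t$. Therefore $u$ is a weak solution.

For every $w\in L_\infty(I;H^1_0)$ with $\cL w\in L_\infty(I;H^{-1})$ we have
\begin{equation}\label{mass}
\frac d{dt}\|w\|^2=2\im\langle\cL w,w\rangle .
\end{equation}
In particular all weak solutions conserve the mass. So $\|u^N(t)\|\to\|u(t)\|$, and $u^N(t)\to u(t)$ strongly in $L_2$ and in $L_4$. It follows that
\begin{equation}\label{enin}
E(u(t))\le E(u_0)\qquad\mbox{for }|t|\le T(R).
\end{equation}

We turn to uniqueness. Since $\bar u(-t)$ is again a solution, it is enough to consider positive times. Let $u,\tilde u$ be weak solutions on $[0,T]$ with $H^1$ norms at most $R$, and let $w=u-\tilde u$. For later use we do not yet assume that $w(0)=0$. Constants may depend on $R$. We have $|\cL w|\le C(|u|^2+|\tilde u|^2)|w|$, so the H\"older and Sobolev inequalities give
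\begin{equation}\label{force}
\|\cL u\|+\|\cL\tilde u\|\le C,\qquad\|\cL w\|_{H^{-1}}\le C\|\cL w\|_{L_{6/5}}\le C\|w\| .
\end{equation}
Put
$$
Y(t)=\sup_{[0,t]}\|w\|^2,\qquad X(t)=\int_0^t\|w\|^2ds .
$$
From \eqref{mass} we get
\begin{equation}\label{Y}
Y(t)\le Y(0)+C\int_0^t\!\int_\Omega\big(|u|^2+|\tilde u|^2\big)|w|^2dx\,ds .
\end{equation}
We apply \eqref{log} on $[0,t]$ to the pairs $(u,w)$ and $(\tilde u,w)$. By \eqref{force}, $X(t)\le J\le CX(t)$. We fix $\epsilon=\epsilon(R)$ so small that the terms with $Y(t)$ are absorbed on the left. If $w(0)=0$, the result is
$$
\dot X(t)\le Y(t)\le CX(t)\ln\big(e+T/X(t)\big)\qquad\mbox{whenever }X(t)>0 .
$$
This is an inequality of type \eqref{ode}. By the Osgood lemma $X\equiv0$, that is, $u=\tilde u$.

Now let $u$ be any weak solution with $H^1$ norm at most $R$. Near each time $s$ it coincides with the solution constructed above from the datum $u(s)$. By \eqref{enin}, $E(u(t))\le E(u(s))$ for $|t-s|\le T(R)$. Exchanging $t$ and $s$ shows that the energy is constant. Since $u$ is continuous in $L_2$ and in $L_4$, the norm $\|u(t)\|_{H^1}$ is continuous. Together with weak continuity this gives $u\in C(I;H^1_0)$. If $\sigma=1$, then $\|u(t)\|_{H^1}^2\le\|u_0\|^2+2E(u_0)$, and the solution extends to all times. Theorem A is proved.

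\section{Proof of Theorem B}

We keep the notation of the previous section and assume $R\ge1$. In \eqref{Y} we split $u$ and $\tilde u$ at a dyadic frequency $N\ge2$ and use \eqref{trunc}, again with small $\epsilon=\epsilon(R)$. This gives
\begin{equation}\label{frozen}
Y(t)\le2Y(0)+C\ln N\int_0^tY\,ds+C\int_0^t\!\int_\Omega\big(|u_{\ge N}|^2+|\tilde u_{\ge N}|^2\big)|w|^2dx\,ds .
\end{equation}
By \eqref{tail} the last term is at most $Ct/N$. The Gronwall inequality yields
$$
Y(t)\le\big(2Y(0)+C/N\big)N^{Ct}\qquad\mbox{for }t\le1 .
$$
Let $\eta(t)=\|w(t)\|/(2R)\le1$. By Theorem A we may assume that $\eta(0)>0$. Choosing $N$ with $2\le N\eta(0)^2<4$, we find constants $C_1,C_2\ge1$ such that
\begin{equation}\label{step}
\eta(t)\le C_1\eta(0)^{1-C_2t}\le C_1\eta(0)^{\exp(-2C_2t)}\qquad\mbox{for }0\le t\le\tau=\frac1{2C_2}.
\end{equation}
The time $\tau$ does not depend on $\eta(0)$, so we can repeat \eqref{step} from the times $\tau,2\tau,\dots$. As $\sum_{k\ge0}e^{-k}<2$, we obtain $\eta(t)\le C_1^3\eta(0)^{\exp(-2C_2t)}$ on $[0,T]$. This gives \eqref{holder}.

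For the second assertion, \eqref{holder} shows that $u^k\to u$ in $C([0,T];L_2)$, and hence in $C([0,T];L_4)$. Let $t_k\to t$. Then $u^k(t_k)\rightharpoonup u(t)$ in $H^1_0$, and $E(u^k(t_k))=E(u^k(0))\to E(u(t))$. So the $H^1$ norms converge, and $u^k(t_k)\to u(t)$ strongly in $H^1_0$. Since $u\in C([0,T];H^1_0)$, the convergence is uniform in time. Theorem B is proved.

\section{Proof of Theorem C}

Here constants depend on $\|u_0\|_{H^1}$, but not on $Z=e+\|Au_0\|$. We compare $u$ with its translate $\tilde u=u(\cdot+h)$, where $0<h\le1$. The Duhamel formula and the bound $\|\cL u\|\le C$ give
\begin{equation}\label{duh}
\big\|\big(u(t+h)-u(t)\big)-\big(e^{-ihA}-1\big)u(t)\big\|\le Ch .
\end{equation}
In particular $\|u(h)-u(0)\|\le CZh$. By Theorem B there is $\tau\in(0,1]$, independent of $Z$, such that
$$
\big\|\big(e^{-ihA}-1\big)u(t)\big\|\le CZh^{7/8}\qquad\mbox{for }0\le t\le2\tau .
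$$
Take $h=\mu^{-2}$ with $\mu\ge2$. On the range of $\Pi_\mu$ the spectrum of $hA$ lies in $[3/4,4]$, where $|e^{-is}-1|\ge c$. Hence $\|u_\mu(t)\|\le CZ\mu^{-7/4}$. By \eqref{point},
\begin{equation}\label{bounded}
\|u_{\ge N}(t)\|_{L_\infty}\le CZN^{-1/4}\le C\qquad\mbox{for }0\le t\le2\tau,
\end{equation}
where we have fixed a dyadic $N$ with $Z^4\le N<2Z^4$.

Now let $h\le\tau$ and $t\le\tau$. Thanks to \eqref{bounded}, the last term of \eqref{frozen} is at most $C\int_0^tY\,ds$. The Gronwall inequality gives
\begin{equation}\label{lip}
\|u(t+h)-u(t)\|\le CZ^{1+Ct}h .
\end{equation}
We insert this into \eqref{duh}, divide by $h$ and let $h\to0$. By the spectral theorem and the Fatou lemma, $u(t)\in\Dom(A)$ and
$$
\ln\big(e+\|Au(t)\|\big)\le C\ln Z\qquad\mbox{for }0\le t\le\tau .
$$
The $H^1$ norm is bounded for all times, so this step can be iterated with the same $\tau$ and $C$. Together with time reversal this proves \eqref{growth}.

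By \eqref{bounded} and \eqref{point}, $u$ is bounded on bounded time intervals. By \eqref{lip}, the function $|u|^2u$ is then locally Lipschitz in time with values in $L_2$. For such a right-hand side the Duhamel formula gives $u\in C(\R;\Dom(A))$. Theorem C is proved.

\section{Appendix}

{\it Proof of Theorem D.} Constants depend only on $(\Omega,g)$. Put $c_\mu^2=\mu^2\|u_\mu\|^2+\|\cL u_\mu\|^2$, so that $\sum_\mu c_\mu(t)^2\le R^2$ for a.e. $t$. The main step is the bilinear bound
\begin{equation}\label{bil}
\int_I\!\int_\Omega|u_\mu|^2|w|^2dx\,dt\le\frac C\mu R^2Y+C\int_Ic_\mu^2\big(\|w\|^2+\|\cL w\|_{H^{-1}}^2\big)dt .
\end{equation}

Assume it for a moment. Let $N=2^K$ and let $\mu_0$ be dyadic. For $\mu_0\le\mu<N$ put $\theta_\mu=\min\{K,(\mu/\mu_0)^{1/2}\}$. Then
$$
\sum\theta_\mu^{-1}\le5,\qquad\sum\theta_\mu\mu^{-1}\le4\mu_0^{-1}.
$$
By \eqref{point} we have $\|u_\mu\|_{L_\infty}\le CR\mu^{1/2}$. We use this for $\mu<\mu_0$, and the Schwarz inequality for the other frequencies:
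$$
|u_{<N}|^2\le C\mu_0R^2+10\sum_{\mu_0\le\mu<N}\theta_\mu|u_\mu|^2 .
$$
Now \eqref{bil} gives
$$
\int_I\!\int_\Omega|u_{<N}|^2|w|^2dx\,dt\le C\mu_0^{-1}R^2Y+C(\mu_0+K)R^2J .
$$
The choice of $\mu_0$ as a large multiple of $1/\epsilon$ proves \eqref{trunc}. To get \eqref{log}, take $N$ comparable with $e+J^{-1}\int_I\|w\|_{H^1}^2dt$ and estimate the contribution of $u_{\ge N}$ by \eqref{tail}.

It remains to prove \eqref{bil}. Fix $\mu$ and put
$$
A_\mu=\mu^2+A,\qquad\|f\|_{1,\mu}=\|A_\mu^{1/2}f\|,\qquad m(x,y)=(1+\mu d(x,y))^{-7}.
$$
Note that $|\nabla_xm|+|\nabla_ym|\le C\mu m$. For a given function $v$ we define
$$
V(t,x)=\mu^3\int_\Omega m(x,y)|v(t,y)|^2dy,\qquad[f]^2=\int_\Omega V\big(|\nabla f|^2+\mu^2|f|^2\big)dx .
$$

{\it {\bf Lemma 1.} Let $W,v$ be Lipschitz functions of $t\in I$ with values in $\Dom(A)$, and let $v=\Pi_\mu v$. Then $\int_I[W]^2dt\le C\cR(W,v)$, where
\begin{multline*}
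\cR(W,v)=\mu\sum_{k=0,1}\|W(t_k)\|_{1,\mu}^2\|v(t_k)\|^2\\
+\int_I\big(\|W\|_{1,\mu}^2+\|\cL W\|^2\big)\big(\mu^2\|v\|^2+\|\cL v\|^2\big)dt .
\end{multline*}}

The lemma is proved below. We apply it with $v=e^{A/\mu^2}u_\mu$. By \eqref{point} we have $|u_\mu|^2\le CV$. Also
$$
\mu^2\|v\|^2+\|\cL v\|^2\le Cc_\mu^2,\qquad\|v(t_k)\|\le CR/\mu .
$$
The function $V$ is bounded and $|\nabla V|\le C\mu V$. So for $f\in\Dom(A)$ and $h\in H^1_0$,
\begin{equation}\label{parts}
\Big|\int_\Omega V(A_\mu f)\bar h\,dx\Big|=\Big|\int_\Omega\big(\nabla f\cdot\nabla(V\bar h)+\mu^2Vf\bar h\big)dx\Big|\le C[f][h].
\end{equation}

For dyadic $\lambda\ge\mu$ let
$$
w^\lambda={\bf 1}_{[\lambda,2\lambda)}(A_\mu^{1/2})w,\qquad W_1^\lambda=\lambda A_\mu^{-1}w^\lambda,\qquad W_2^\lambda=\lambda^{-1}w^\lambda .
$$
Then $w=\sum_\lambda w^\lambda$. For $\lambda'\le\lambda$, inequality \eqref{parts} gives
$$
\Big|\int_\Omega Vw^\lambda\overline{w^{\lambda'}}dx\Big|\le C\frac{\lambda'}\lambda[W_1^\lambda][W_2^{\lambda'}] .
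$$
By the Schur test,
\begin{equation}\label{schur}
\int_\Omega V|w|^2dx\le C\sum_\lambda\big([W_1^\lambda]^2+[W_2^\lambda]^2\big).
\end{equation}
The functions $W_j^\lambda$ have bounded spectral support, so they are Lipschitz in time with values in $\Dom(A)$. The spectral theorem gives, for $j=1,2$,
$$
\sum_\lambda\|W_j^\lambda\|_{1,\mu}^2\le4\|w\|^2,\qquad\sum_\lambda\|\cL W_j^\lambda\|^2\le4\|A_\mu^{-1/2}\cL w\|^2\le4\|\cL w\|_{H^{-1}}^2 .
$$
We integrate \eqref{schur} over $I$, apply Lemma 1 to each term and sum over $\lambda$. This proves \eqref{bil}, and with it Theorem D.

\medskip

{\it The virial inequality.} Lemma 1 will follow from an estimate in coordinates. Let $D$ be either $\R^3$ or $\{x_3>\gamma(x_1,x_2)\}$, with $\gamma$ globally Lipschitz. Let $a(x)$ be a real symmetric matrix on $\R^3$ which is bounded, Lipschitz and uniformly positive. On $D\times D\subset\R^6$, with the Lebesgue measure, we put
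$$
\cG(x,y)=a(x)\oplus a(y),\qquad\cP=\dv(\cG\nabla\,\cdot\,),\qquad\nabla_-=\nabla_x-\nabla_y .
$$

{\it {\bf Lemma 2.} Let $U$ be a Lipschitz function of $t\in I$ with values in $H^1_0(D\times D)$, and let $H=iU_t+\cP U\in L_\infty(I;L_2)$. Then for all $\mu\ge1$, with $C$ independent of $\mu$ and $I$,
\begin{multline}\label{virial}
\mu\int_I\!\int_{D\times D}\frac{|\nabla_-U|^2+\mu^2|U|^2}{(1+\mu|x-y|)^7}\,dx\,dy\,dt\\
\le C\sum_{k=0,1}\|U(t_k)\|\,\|\nabla U(t_k)\|+C\int_I\big(\|\nabla U\|^2+\mu^2\|U\|^2+\|H\|^2\big)dt .
\end{multline}}

{\it Proof.} We first construct the multiplier. Let $a_\mu$ be a mollification of $a$ at the scale $1/\mu$. It has the same ellipticity bounds as $a$, and
$$
|a_\mu-a|\le C/\mu,\qquad|\nabla a_\mu|\le C,\qquad|\nabla^2a_\mu|\le C\mu .
$$
For a symmetric matrix $S$ with these ellipticity bounds and for $z\in\R^3$ put
$$
r=(\mu^{-2}+S^{-1}z\cdot z)^{1/2},\qquad b=z/r,\qquad q=\dv_zb .
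$$
Then $r$ is comparable with $\mu^{-1}+|z|$ and $r^{-1}\le\mu$. By homogeneity in $(\mu^{-1},z)$ we have $|\partial_S^\alpha\partial_z^\beta b|\le C_{\alpha\beta}r^{-|\beta|}$. We need two facts about signs:
\begin{equation}\label{signs}
\Big(\sum_lS_{jl}\,\partial_{z_l}b_k\Big)_{j,k}=\frac Sr-\frac{z\otimes z}{r^3}\ge\frac S{\mu^2r^3},\qquad\dv_z(S\nabla_zq)=-\frac{15}{\mu^4r^7}.
\end{equation}
The first is the Schwarz inequality. For the second, substitute $z=S^{1/2}\zeta$. Then $q=\Delta_\zeta r$, and the formula reduces to the identity $\Delta^2(1+|\zeta|^2)^{1/2}=-15(1+|\zeta|^2)^{-7/2}$ in $\R^3$.

From now on $r$, $b$, $q$ and their derivatives are evaluated at $S=a_\mu(x)$, $z=x-y$. We have
\begin{equation}\label{freeze}
|a(x)-S|+|a(y)-S|\le Cr .
\end{equation}
Define a smooth vector field on $\R^6$ by
$$
B(x,y)=(b+\kappa e_3,\ -b+\kappa e_3),\qquad\kappa=(1+{\rm Lip}\,\gamma)\sup|b| ,
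$$
with $\kappa=0$ if $D=\R^3$. Then $|B|\le C$ and $|\nabla B|\le C\mu$. For small $s>0$ the map $\Phi_s={\rm id}+sB$ is a diffeomorphism of $\R^6$. By the choice of $\kappa$, it sends $D\times D$ into itself.

Next we use this inclusion in place of a boundary integral. Fix a time at which $\cP U\in L_2$, extend $U$ by zero, and put $U_s=U\circ\Phi_s^{-1}$. Then $U_s\in H^1_0(D\times D)$, and $(U_s-U)/s\to-B\cdot\nabla U$ in $L_2$. The form $Q(U)=\int\cG\nabla U\cdot\nabla\bar U$ is convex, so
$$
Q(U_s)-Q(U)\ge-2\re\int\cP\bar U\,(U_s-U).
$$
On the other hand, a change of variables and the bound $|\cG\circ\Phi_s-\cG|\le Cs$ give
$$
Q(U_s)-Q(U)\le s\int\big(\dv B\ \cG\nabla U\cdot\nabla\bar U-2\Xi\big)+Cs\|\nabla U\|^2+O(s^2),
$$
where
$$
\Xi=\re\sum_{k,l=1}^6(\cG\nabla\bar U)_l\,\partial_lB_k\,\partial_kU .
$$
Dividing by $s$ and letting $s\downarrow0$, we obtain
\begin{equation}\label{rellich}
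-2\re\int\cP\bar U\,B\cdot\nabla U\ge\int\big(2\Xi-\dv B\ \cG\nabla U\cdot\nabla\bar U\big)-C\|\nabla U\|^2 .
\end{equation}

Now let $\cM(t)=\im\int\bar U\,B\cdot\nabla U$. This is a Lipschitz function and $|\cM|\le C\|U\|\|\nabla U\|$. Integration by parts and the equation $U_t=i(\cP U-H)$ give
$$
\cM'=\re\int(\bar H-\cP\bar U)(2B\cdot\nabla U+U\dv B).
$$
Since $U\dv B\in H^1_0$, we have
$$
-\re\int\cP\bar U\,U\dv B=\int\dv B\ \cG\nabla U\cdot\nabla\bar U+\frac12\int\cG\nabla\dv B\cdot\nabla|U|^2 .
$$
We add this to \eqref{rellich} and write $\mathcal E=\|\nabla U\|^2+\mu^2\|U\|^2+\|H\|^2$. The result is
\begin{equation}\label{Mprime}
\cM'\ge2\int\Xi+\frac12\int\cG\nabla\dv B\cdot\nabla|U|^2-C\mathcal E .
\end{equation}

Consider the first term. We have $\nabla_xb=\nabla_zb+O(1)$, $\nabla_yb=-\nabla_zb$ and $|\nabla_zb|\le C/r$. By \eqref{freeze}, replacing $\cG$ by $S\oplus S$ costs only $O(|\nabla U|^2)$. Hence, by \eqref{signs},
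\begin{equation}\label{first}
\Xi=\re\sum_{k,l=1}^3(S\nabla_-\bar U)_l\,\partial_{z_l}b_k\,(\nabla_-U)_k+O(|\nabla U|^2)\ge\frac{c|\nabla_-U|^2}{\mu^2r^3}-C|\nabla U|^2 .
\end{equation}

For the second term write $\dv B=2q+\psi$, where $\psi=\sum_k\partial_Sb_k[\partial_ka_\mu(x)]$ satisfies $|\nabla\psi|\le C\mu$. Since $|\partial_Sq|\le C/r$ and $|\nabla_zq|\le C/r^2$, inequality \eqref{freeze} yields
$$
\tfrac12\cG\nabla\dv B=\Gamma+O(\mu),\qquad\Gamma=(S\nabla_zq,\,-S\nabla_zq).
$$
The field $\Gamma$ is smooth on $\R^6$. By \eqref{signs},
$$
\dv\Gamma=2\dv_z(S\nabla_zq)+O(r^{-2})=-30\mu^{-4}r^{-7}+O(\mu^2).
$$
One more integration by parts gives
\begin{equation}\label{second}
\frac12\int\cG\nabla\dv B\cdot\nabla|U|^2\ge30\int\frac{|U|^2}{\mu^4r^7}-C\mathcal E .
\end{equation}
Finally, $\mu r$ is comparable with $1+\mu|x-y|$. We insert \eqref{first} and \eqref{second} into \eqref{Mprime} and integrate over $I$. This proves \eqref{virial}.

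\medskip

{\it Proof of Lemma 1.} By (G) there are finitely many smooth charts, smooth functions $\chi_j$ supported in them, and $r_0>0$ with the following properties.

(i) Any two points of $\Omega$ at distance less than $r_0$ lie in the interior of $\{\chi_j=1\}$ for some $j$.

(ii) Near the support of $\chi_j$, the set $\Omega$ coincides with a domain $D$ as above, and $g^{-1}$ coincides with a matrix $a$ as above. There the coordinate distance is at most $Cd$.

If $\Omega\subset\R^3$ is unbounded, one of the charts is $\Omega$ itself, with $D=\R^3$ and with $\chi_j=1$ outside a neighborhood of $\partial\Omega$. All $\chi_j$ have bounded derivatives.

The metric is Lipschitz, so for $f\in\Dom(A)$ we have $\chi_jf\in H^1_0(D)$ and
$$
\dv\big(a\nabla(\chi_jf)\big)=-\chi_jAf+O(|f|+|\nabla f|)\qquad\mbox{in }D .
$$
Thus Lemma 2 applies to $U(t,x,y)=(\chi_jW)(t,x)\,(\chi_jv)(t,y)$. Using $\|v\|_{H^1}\le2\mu\|v\|$ and $\mu\|W\|\le\|W\|_{1,\mu}$, we find
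$$
\|\nabla U\|+\mu\|U\|\le C\|W\|_{1,\mu}\|v\|,
$$
$$
\|H\|\le C\big(\|\cL W\|+\|W\|_{1,\mu}\big)\|v\|+C\mu^{-1}\|W\|_{1,\mu}\|\cL v\| .
$$
So the right-hand side of \eqref{virial} is at most $C\mu^{-2}\cR(W,v)$.

Where $\chi_j=1$ near both $x$ and $y$, we have $\nabla_-U=v(y)\nabla W(x)-W(x)\nabla v(y)$ in coordinates. Where $d(x,y)\ge r_0$ we have $\mu m\le C$, so this region contributes at most $C\cR(W,v)$ to each of the next two estimates. Summing over $j$, we obtain
\begin{equation}\label{zero}
\mu^5\int_I\!\iint m|W(x)|^2|v(y)|^2\le C\cR(W,v),
\end{equation}
\begin{equation}\label{one}
\mu^3\int_I\!\iint m|\nabla W(x)|^2|v(y)|^2\le C\cR(W,v)+C\mu^3\int_I\!\iint m|W(x)|^2|\nabla v(y)|^2,
\end{equation}
where the double integrals are over $\Omega\times\Omega$.

To handle the last term put $\tilde v=\mu^{-2}Av$. For fixed $x$ we test $Av$ with $m(x,\cdot)\bar v$ and use $|\nabla_ym|\le C\mu m$. This gives
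$$
\int_\Omega m|\nabla v|^2dy\le C\mu^2\int_\Omega m\big(|v|^2+|\tilde v|^2\big)dy .
$$
We have $\tilde v=\Pi_\mu\tilde v$ and $\cR(W,\tilde v)\le16\cR(W,v)$. Hence \eqref{zero}, applied to $v$ and to $\tilde v$, bounds the last term of \eqref{one} by $C\cR(W,v)$. The sum of the left-hand sides of \eqref{zero} and \eqref{one} equals $\int_I[W]^2dt$. Lemma 1 is proved.

\end{document}
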